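\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ii}{\mathrm i}

\begin{document}

\title[Isoparametric submanifolds and Kac-Moody algebras]{Isoparametric submanifolds in Hilbert space come from affine Kac-Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complete, connected, full and irreducible isoparametric submanifold of rank at least two in an infinite dimensional separable Hilbert space is a principal orbit of a path group $P(G,K_0\times K_1)$, where $K_0$ and $K_1$ are symmetric subgroups of a compact Lie group $G$. This confirms the conjecture that all such submanifolds arise from isotropy representations of symmetric spaces of affine Kac-Moody type. On the way we strengthen the rigidity theorem of Gorodski and Heintze: the submanifold is determined by finitely many compact slices of rank two, and hence by the restrictions of $\alpha_x$ and $(\nabla\alpha)_x$ to a finite dimensional subspace of one tangent space.
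\end{abstract}

\maketitle

\section{Introduction}

By the work of Thorbergsson~\cite{Th} and Dadok~\cite{Da}, a compact, full and irreducible isoparametric submanifold of rank at least three in Euclidean space is a principal orbit of the isotropy representation of a symmetric space. Terng~\cite{Te1} carried the theory of isoparametric submanifolds over to Hilbert space. It has been conjectured that the same conclusion holds there in rank at least two, with symmetric spaces of affine Kac-Moody type in place of the classical ones; see~\cite{Te2,HPTT} and the introduction of~\cite{GH}. In this paper we prove that conjecture.

The isotropy representations in question can be described concretely. Let $G$ be a compact simply connected Lie group with Lie algebra $\fu$, and let $K_0$, $K_1$ be the fixed groups of two involutions $\rho_0$, $\rho_1$ of $G$. The group
\[ P(G,K_0\times K_1)=\{g\in H^1([0,1],G)\;|\;g(0)\in K_0,\ g(1)\in K_1\} \]
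acts isometrically on $L^2([0,1],\fu)$ by $g*w=gwg^{-1}-g'g^{-1}$, and its principal orbits are isoparametric~\cite{Te2}. These actions are the isotropy representations, restricted to a horosphere, that belong to the involutions of the second kind of affine Kac-Moody algebras~\cite{HPTT,HG}.

Let now $M$ be a connected, complete, full and irreducible isoparametric submanifold of rank $n\geq2$ in an infinite dimensional separable Hilbert space $V$ (the terminology is recalled in section~\ref{prelim}).

\medskip
\noindent\textbf{Theorem A.} \textit{There are $G$, $\rho_0$, $\rho_1$ as above such that $M$ is congruent to a principal orbit of $P(G,K_0\times K_1)$, the inner product on $\fu$ being a negative multiple of the Killing form. Either $G$ is simple, or $G$ is the product of two copies of a simple group and both involutions interchange the factors.}
\medskip

The second alternative gives the actions associated with $\sigma$-actions, cf.~\cite{Mo}. The assumption on the rank cannot be dropped, since there are inhomogeneous isoparametric hypersurfaces in Hilbert space~\cite{TT}.

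The closest earlier results are the following. Heintze and Liu~\cite{HL} proved that $M$ is homogeneous, by constructing canonical one-parameter groups of isometries. Weinl~\cite{We} obtained the conclusion of Theorem~A under additional assumptions. Gorodski and Heintze~\cite{GH} showed that the canonical one-parameter groups are generated by everywhere defined Killing fields. They deduced that $M$ is determined by its second fundamental form $\alpha_x$ and the covariant derivative $(\nabla\alpha)_x$ at one point, and they attached an affine root system to $M$ (see also~\cite{GH2}). Their Killing fields are our basic tool.

The finite dimensional case suggests how to proceed. A real semisimple Lie algebra can be rebuilt from its subalgebras of rank two that belong to pairs of simple restricted roots, and in an orbit of the isotropy representation these subalgebras are visible as slices. Our $M$ has such slices too. Let $H_1,\dots,H_{n+1}$ be the walls of the alcove that contains $x$ in the affine normal space $\Sigma=x+\nu_xM$. Write $i\sim j$ if $H_i$ and $H_j$ are distinct and not orthogonal. For $i\sim j$ let $L_{ij}$ be the slice through $x$ which focalizes along $H_i\cap H_j$, and put $V_{ij}=\nu_xM\oplus T_xL_{ij}$. There are at most $n+1$ of these slices, and all are compact.

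\medskip
\noindent\textbf{Theorem B.} \textit{Let $\tilde M\subset\tilde V$ be a second submanifold of the same kind and rank, with base point $\tilde x$. Suppose that for each pair $i\sim j$ we are given an isometry $x+V_{ij}\to\tilde x+\tilde V_{ij}$ which takes $x$ to $\tilde x$, $L_{ij}$ to $\tilde L_{ij}$, and $H_k$ to $\tilde H_k$ for all $k$. If any two of these isometries agree where both are defined, then they extend to an isometry $V\to\tilde V$ that maps $M$ onto $\tilde M$.}
\medskip

In particular, the tensors $\alpha_x$ and $(\nabla\alpha)_x$ in the rigidity theorem of~\cite{GH} need only be known on the finite dimensional space $\sum_{i\sim j}T_xL_{ij}$ (Corollary~\ref{finite}).

The proof of Theorem~B has two steps. In section~\ref{comm} we show that Killing fields belonging to non-parallel focal hyperplanes satisfy on all of $V$ the commutator relations which they satisfy on a slice. In section~\ref{rigid} we spread the given isometries over all alcoves and use these relations to construct the graph of the extension. The case of parallel hyperplanes, which is the difficult one in~\cite{GH}, is reduced to the non-parallel case by a short formal argument. To prove Theorem~A it then suffices to find a path group orbit with the same slices as $M$. In section~\ref{algebra} we glue the simple Lie algebras of the $L_{ij}$ to a graded Lie algebra. In section~\ref{loop} we show that it is a real form of a loop algebra; the reason is that the normals of a simplex satisfy a linear relation with positive coefficients. The orbit is constructed in section~\ref{class}. No case by case analysis is needed.

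Several of these ideas have models elsewhere. Theorem~B is patterned on the extension theorems for spherical and twin buildings~\cite{Ti,MR}, and the use of commutator relations on Steinberg's presentations~\cite{St}. Eschenburg and Heintze~\cite{EH} constructed the symmetric Lie algebra directly from a finite dimensional polar representation. The diagram in section~\ref{loop} is of the kind used to describe almost split real forms in~\cite{BBBR}.

\section{Preliminaries}\label{prelim}

General references are~\cite{Te1,PT} and~\cite[\S2]{GH}. A proper Fredholm submanifold of a Hilbert space is \emph{isoparametric} if its normal bundle is globally flat and the shape operators along any parallel normal field are conjugate. It is \emph{full} if it lies in no proper closed affine subspace, and then its \emph{rank} is its codimension. It is \emph{irreducible} if it is not an extrinsic product.

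\emph{From now on $M\subset V$ is as in Theorem~A, and $x\in M$ is fixed.} Note that $M$ is closed in $V$.

\subsection{Focal hyperplanes and slices}
Put $\nu=\nu_xM$ and $\Sigma=x+\nu$, and let $\cH$ be the set of focal hyperplanes in $\Sigma$. To $H\in\cH$ belong a curvature normal $v_H$, with $H=\{x+\xi\;|\;\langle\xi,v_H\rangle=1\}$, and a finite dimensional eigenspace $E_H\subset T_xM$ of the shape operators. The common kernel of the shape operators is $E_0$, and $v_0=0$. Thus $V$ is the Hilbert sum of $\nu$, $E_0$ and the $E_H$.

The reflections $s_H$ in the $H\in\cH$ generate an irreducible affine Weyl group $W$, which permutes $\cH$. The alcove $C$ containing $x$ is a simplex with walls $H_1,\dots,H_{n+1}$. We abbreviate the index $H_i$ to $i$. Since $n\geq2$, no two walls are parallel. The graph defined by $\sim$ is connected; it is a tree, or else a cycle in which adjacent walls meet at the angle $\pi/3$.

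A \emph{flat} is an intersection $F=H\cap H'$ of two non-parallel focal hyperplanes. Let $\cH_F=\{J\in\cH\;|\;F\subset J\}$. The line through $v_H$ and $v_{H'}$ misses $0$, and it contains $v_J$ exactly when $J\in\cH_F$. Put
\[ V_F=\nu\oplus\bigoplus_{J\in\cH_F}E_J. \]
The \emph{slice} $L_F\subset x+V_F$ is the leaf through $x$ of the distribution defined by $\bigoplus_{J\in\cH_F}E_J$. It is compact, totally geodesic in $M$, and isoparametric of rank two in its affine span. We call $F$ \emph{irreducible} if $\cH_F$ has more than two elements. Otherwise $\cH_F$ consists of two orthogonal hyperplanes. Every $H\in\cH$ contains an irreducible flat. The flat $F_{ij}=H_i\cap H_j$ is irreducible if and only if $i\sim j$, and we abbreviate the index $F_{ij}$ to $ij$.

\subsection{The canonical Killing fields}
By a Killing field we mean an affine map $X:V\to V$ whose linear part $X_*$ is bounded and skew-symmetric. The bracket is $[X,Y]=X_*\circ Y-Y_*\circ X$. For each $u\in E_H$, Heintze and Liu~\cite{HL} defined a one-parameter group of isometries of $V$ which preserves $M$ and moves $x$ with initial velocity $u$. By~\cite[Theorem~A]{GH} it is generated by a Killing field. Let $\fk_H$ be the set of these fields. We shall use the following known facts.

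\begin{enumerate}
\item[(K1)] $\fk_H$ is a vector space, and $X\mapsto X(x)$ is an isomorphism onto $E_H$. For $X\in\fk_H$ and $\xi\in\nu$ we have $X(x+\xi)=(1-\langle\xi,v_H\rangle)X(x)$ and $X_*E_H\subset E_H\oplus\R v_H$ \cite[\S\S3.1, 3.4]{GH}.

\item[(K2)] Let $X\in\fk_H$ and $J\in\cH\cup\{0\}$, $J\neq H$. Then $X_*E_J$ lies in the closed sum of those $E_{J'}$, $J'\in\cH\cup\{0\}$, for which $J'\neq H,J$ and $v_{J'}$ is on the line through $v_H$ and $v_J$ \cite[\S\S3.4, 3.5]{GH}.

\item[(K3)] Let $F$ be irreducible, and take the center of $L_F$, which lies on $F$, as origin. Then $L_F$ is a principal orbit of the isotropy representation of a real simple Lie algebra $\fs_F=\fk^F\oplus\fp^F$ of real rank two. Here $\fp^F=\fa^F\oplus T_xL_F$, and $\fa^F=\mathrm{span}\{v_H\;|\;H\in\cH_F\}$ is maximal abelian in $\fp^F$. Each $H\in\cH_F$ corresponds to an indivisible positive restricted root $\lambda$, with $E_H=\fp^F_\lambda\oplus\fp^F_{2\lambda}$. Restriction to the affine span of $L_F$ maps $\fk_H$ onto $\fk^F_\lambda\oplus\fk^F_{2\lambda}$. The restricted fields are the canonical Killing fields of $L_F$, so they depend only on the submanifold $L_F$. The subspace $E_H':=\fp^F_\lambda$ does not depend on $F$ \cite[Prop.~2.2, Lemma~4.2]{HL}, \cite[\S\S2, 3.1, 3.3]{GH}.

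\item[(K4)] $\cH$, $E_H$, $E'_H$ and $\fk_H$ do not change if $x$ is replaced by another point of $M\cap\Sigma$ \cite[\S3.2]{GH}. Hence an isometry $g$ preserving $M$ and $\Sigma$ satisfies $g_*E_H=E_{gH}$, $g_*E'_H=E'_{gH}$ and $g\fk_Hg^{-1}=\fk_{gH}$.

\item[(K5)] The orbit of $x$ under the group generated by all $\exp\fk_H$ is dense in $M$. Indeed, it is the set of points joined to $x$ by chains of finite dimensional curvature spheres, which is dense by~\cite[Theorem~B]{HL}.
\end{enumerate}

We note two consequences. If $X\in\fk_H$ and $0\neq X(x)\in E_H'$, then by (K3) the flow of $X$ rotates $\Sigma+\R X(x)$ about $H$. So \emph{some element of $\exp\fk_H$ preserves $\Sigma$ and induces $s_H$ on it}. Secondly, if a Killing field $Z$ is tangent to $M$ and vanishes on $\Sigma$, then its flow preserves $M$ and fixes $\Sigma$ pointwise. So \emph{$Z_*$ preserves $E_0$ and all $E_H$, $E'_H$, and $Z$ normalizes all $\fk_H$}.

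\subsection{Path group actions}\label{path}
Let $G$, $\rho_0$, $\rho_1$ be as in the introduction. We allow any interval $[0,\ell]$ in place of $[0,1]$; this only amounts to rescaling the inner product on $\fu$. The groups $K_0$, $K_1$ and $P=P(G,K_0\times K_1)$ are connected, and the action of $P$ is proper Fredholm. Let $\fb$ be a maximal abelian subspace of $\{\xi\in\fu\;|\;\rho_0\xi=\rho_1\xi=-\xi\}$. Then the constant paths with values in $\fb$ form a section: they meet all orbits, and always orthogonally. The principal orbits are isoparametric, and the orbits of $P$ are the parallel and focal manifolds of any principal orbit~\cite{Te2,HPTT}. The end point map onto a non-focal parallel manifold is a diffeomorphism~\cite{Te1}, so every orbit of codimension $\dim\fb$ is principal.

\section{Commutator relations}\label{comm}

The first lemma says that brackets which can be computed in a slice have no hidden part outside that slice. It refines the commutator formula obtained from the Gauss equation in~\cite[\S5]{GH}.

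\begin{lem}\label{bracket}
Let $H,H'\in\cH$ be non-parallel, $F=H\cap H'$, $X\in\fk_H$ and $Y\in\fk_{H'}$. Then
\[ X_*E_{H'}\subset\bigoplus_JE_J\quad\text{and}\quad[X,Y]\in\bigoplus_J\fk_J, \]
where $J$ runs over $\cH_F\setminus\{H,H'\}$.
\end{lem}

\begin{proof}
The first assertion is (K2). Next, there is $Z\in\bigoplus_J\fk_J$ such that $R=[X,Y]-Z$ vanishes on $x+V_F$. For irreducible $F$ this follows from (K3) and the relation $[\fk^F_\lambda,\fk^F_\mu]\subset\fk^F_{\lambda+\mu}+\fk^F_{\lambda-\mu}$. For reducible $F$, (K1) and (K2) show that $Z=0$ will do.

The field $R$ is tangent to $M$ and vanishes on $\Sigma$, so $R_*$ preserves every $E_J$, $J\in\cH\cup\{0\}$. It remains to show that $\langle R_*u,u'\rangle=0$ for $u,u'\in E_J$ and $J\notin\cH_F$. For such $J$, the lines joining $v_J$ to $v_H$ and to $v_{H'}$ meet only in $v_J$. Hence (K2) gives $X_*E_J\perp Y_*E_J$, and also $Z_*E_J\perp E_J$. Therefore
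\[ \langle R_*u,u'\rangle=\langle X_*u,Y_*u'\rangle-\langle Y_*u,X_*u'\rangle-\langle Z_*u,u'\rangle=0.\qedhere \]
\end{proof}

The second lemma is a variant of a result in~\cite[\S4]{GH}.

\begin{lem}\label{span}
Let $H,H'\in\cH$ be neither parallel nor orthogonal, and $F=H\cap H'$. Then $E_H$ is spanned by the $E_H$-components of the vectors $Y_*u$ with $Y\in\fk_{H'}$, $u\in E_J$ and $J\in\cH_F\setminus\{H,H'\}$.
\end{lem}

\begin{proof}
Suppose $w\in E_H$ is orthogonal to all these vectors. By skew-symmetry and Lemma~\ref{bracket}, $Y_*w=0$ for all $Y\in\fk_{H'}$. Choose $Y$ such that $\exp Y$ induces $s_{H'}$ on $\Sigma$. Then $w=(\exp Y)_*w$ lies in $E_H\cap E_{s_{H'}H}$, which is zero because $s_{H'}H\neq H$.
\end{proof}

\section{Rigidity}\label{rigid}

In this section we prove Theorem~B. Objects belonging to $\tilde M$ carry a tilde. We identify $\Sigma$ with $\tilde\Sigma$ by the common restriction of the given isometries. Then $x$, $\nu$ and $C$ are the same for both submanifolds, and hence so are $W$ and $\cH$.

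Given a linear isometry $\varphi:E_H\to\tilde E_H$ and $X\in\fk_H$, let $X^\varphi\in\tilde\fk_H$ be the field which equals $\varphi\circ X$ on $\Sigma$. An \emph{$F$-isomorphism} is a linear isometry $\varphi:V_F\to\tilde V_F$ which is the identity on $\nu$ and, for all $H\in\cH_F$, maps $E_H$ onto $\tilde E_H$ and satisfies
\[ \varphi X_*=X^\varphi_*\varphi\quad\text{on $V_F$, for all }X\in\fk_H. \]
By (K3), the linear part $\psi_{ij}$ of the given isometry is an $F_{ij}$-isomorphism for $i\sim j$. Its restriction $\psi_i$ to $E_i$ does not depend on $j$. If $H_i\perp H_j$, then $\psi_{ij}:=\mathrm{id}_\nu\oplus\psi_i\oplus\psi_j$ is an $F_{ij}$-isomorphism as well, by (K1) and (K2).

\subsection{Extension to all focal hyperplanes}

\begin{prop}\label{extend}
There are linear isometries $\psi_H:E_H\to\tilde E_H$, $H\in\cH$, such that $\mathrm{id}_\nu\oplus\bigoplus_{H\in\cH_F}\psi_H$ is an $F$-isomorphism for every flat $F$, and equals $\psi_{ij}$ for $F=F_{ij}$.
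\end{prop}

\begin{proof}
Consider the group of pairs $(g,\tilde g)$ of isometries which preserve $M$ and $\tilde M$ respectively, preserve $\Sigma$, and agree on $\Sigma$. By (K4) it acts, through $\varphi\mapsto\tilde g_*\varphi g_*^{-1}$, on the isometries $E_H\to\tilde E_H$ (with varying $H$) and on the $F$-isomorphisms (with varying $F$).

Let $R_i$ be the set of pairs $(\exp X,\exp X^{\psi_i})$, $X\in\fk_i$, for which $\exp X$ preserves $\Sigma$ and induces $s_i$. It is nonempty and closed under inversion. Since $\psi_{ij}$ intertwines $X$ and $X^{\psi_i}$, the elements of $R_i$ belong to the above group and fix $\psi_{ij}$ for all $j\neq i$. Let $\mathcal N$ be the group generated by the $R_i$, and let $\pi:\mathcal N\to W$ be the restriction to $\Sigma$. If $q\in\mathcal N$ and $q\cdot\psi_k=\psi_j$, then $qR_kq^{-1}=R_j$. Put
\[ T=\{t\in\ker\pi\;|\;t\cdot\psi_i=\psi_i\text{ for all }i\}. \]
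We claim that $T=\ker\pi$.

An element of $R_iR_i$ lies in $\ker\pi$ and fixes all $\psi_{ij}$, so $R_iR_i\subset T$. Moreover $T$ normalizes each $R_i$. For $r\in R_i$ and $t\in T$ we get $rtr^{-1}=r(tr^{-1}t^{-1})t\in T$. Thus $T$ is normal in $\mathcal N$, and $R_i$ maps to a single involution of $\mathcal N/T$.

Now let $i\neq j$, let $m$ be the order of $s_is_j$, and choose $r_1,\dots,r_m$ alternately from $R_i$ and $R_j$, starting with $R_i$. Say $r_m\in R_k$, and put $q=r_1\cdots r_{m-1}$. The braid relation in $W$ gives $\pi(q)H_k=H_j$. Since $q$ fixes $\psi_{ij}$, we have $q\cdot\psi_k=\psi_j$, and therefore
\[ r_1\cdots r_m\in R_j\,r_1\cdots r_{m-1}. \]
So the generators of $\mathcal N/T$ satisfy the Coxeter relations of $W$. Hence $\mathcal N/T\to W$ is an isomorphism, as claimed.

For an alcove $C'=\pi(r)C$ and its wall $H=\pi(r)H_i$ we may thus define $\psi_H^{C'}=r\cdot\psi_i$, independently of the choice of $r$. Consider the codimension two face of $C'$ which spans $F=\pi(r)F_{ij}$. The alcoves around this face are the $C''=\pi(rq)C$ with $q$ in the group generated by $R_i$ and $R_j$, and such $q$ fix $\psi_{ij}$. Therefore:
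\begin{itemize}
\item[($*$)] for all alcoves $C''$ around this face and all their walls $H\supset F$, the maps $\psi_H^{C''}$ are restrictions of one $F$-isomorphism, namely $r\cdot\psi_{ij}$.
\end{itemize}
A hyperplane $H\in\cH$ is tiled by codimension one faces of alcoves. As $n\geq2$, any two of these faces are joined by a chain in which consecutive members share a face of codimension two in $\Sigma$. By ($*$), $\psi_H:=\psi_H^{C'}$ does not depend on $C'$. Finally, every flat $F$ contains a codimension two face, and every $H\in\cH_F$ is a wall of some alcove around it. So ($*$) gives the proposition.
\end{proof}

\subsection{The graph of the congruence}
We work in $V\oplus\tilde V$ and write $X^\psi$ for $X^{\psi_H}$. All sums in this subsection are algebraic, and a product of spaces denotes the span of the products. Let $\Delta$ be the diagonal of $\nu\oplus\nu$. For a class $\beta$ of parallel focal hyperplanes, let $B_\beta$ be the sum of the graphs of the $\psi_H$, $H\in\beta$. Let $D_\beta$ be the span of the operators $X_*\oplus X_*^\psi$ with $X\in\fk_H$, $H\in\beta$. Put
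\[ B^\beta=\sum_{\gamma\neq\beta}B_\gamma,\quad D^\beta=\sum_{\gamma\neq\beta}D_\gamma,\quad B=\Delta+\sum_\beta B_\beta,\quad D=\sum_\beta D_\beta. \]
We have the relations
\begin{gather}
D_\beta\Delta=B_\beta,\label{r1}\\
D_\beta B^\beta\subset B^\beta,\qquad[D_\beta,D^\beta]\subset D^\beta,\label{r2}\\
B_\beta\subset B^\beta+D^\beta B^\beta.\label{r3}
\end{gather}
Indeed, \eqref{r1} is (K1). The others follow from Proposition~\ref{extend} and Lemmas~\ref{bracket} and~\ref{span}, because distinct members of $\cH_F$ are never parallel. For the second part of~\eqref{r2}, note that $[X,Y](x)$ and $[X^\psi,Y^\psi](x)$ correspond under the $F$-isomorphism. So if Lemma~\ref{bracket} gives $[X,Y]=\sum Z_J$, then applied to $\tilde M$ it gives $[X^\psi,Y^\psi]=\sum Z_J^\psi$.

\begin{lem}\label{inv}
$U:=B+DB$ is the smallest $D$-invariant subspace containing $\Delta$.
\end{lem}

\begin{proof}
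By~\eqref{r1} only the invariance has to be shown. By~\eqref{r1} and~\eqref{r2} we have $U=B+\sum_\beta D_\beta B_\beta$. So we must check that $D_\gamma D_\beta B_\beta\subset U$. If $\gamma\neq\beta$, then~\eqref{r2} gives
\[ D_\gamma D_\beta B_\beta\subset D_\beta D_\gamma B_\beta+[D_\gamma,D_\beta]B_\beta\subset DB. \]
For $\gamma=\beta$ consider the subspace $B^\beta+D^\beta B^\beta$ of $U$. It is $D_\beta$-invariant by~\eqref{r2} and contains $B_\beta$ by~\eqref{r3}. Hence it contains $D_\beta D_\beta B_\beta$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $Q((v,\tilde v),(w,\tilde w))=\langle v,w\rangle-\langle\tilde v,\tilde w\rangle$. The elements of $D$ are skew for $Q$, and $Q(B,B)=0$ because the $\psi_H$ are isometries. Since $D\Delta\subset B$, it follows that $Q(DB,\Delta)=0$ and thus $Q(U,\Delta)=0$. The $Q$-orthogonal space of $U$ is therefore a $D$-invariant subspace containing $\Delta$. By Lemma~\ref{inv} it contains $U$.

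So $Q$ vanishes on $U$, and the closure of $U$ is the graph of a linear isometry $\Psi:V_1\to\tilde V_1$ between closed subspaces. For all $H$ and $X\in\fk_H$, the space $V_1$ contains $X(x)$ and is invariant under $X_*$. Hence $x+V_1$ is invariant under $\exp X$, and it contains $M$ by (K5). As $M$ is full, $V_1=V$. In the same way $\tilde V_1=\tilde V$.

The isometry $x+v\mapsto x+\Psi v$ extends the given ones and conjugates $\exp X$ to $\exp X^\psi$. By (K5) it maps $M$ onto $\tilde M$.
\end{proof}

\begin{cor}\label{finite}
$M$ is determined up to congruence by the restrictions of $\alpha_x$ and $(\nabla\alpha)_x$ to the finite dimensional space $S=\sum_{i\sim j}T_xL_{ij}$.
\end{cor}

\begin{proof}
Suppose that isometries $\nu\to\tilde\nu$ and $S\to\tilde S$ carry these restrictions to those for $\tilde M$. The restriction of $\alpha_x$ determines $v_H$ and $E_H$ for all $H$ with $E_H\subset S$. So the isometries match the walls of the two alcoves and the spaces $V_{ij}$. The slices are totally geodesic, so their second fundamental forms and the covariant derivatives of these correspond as well. By the finite dimensional case of~\cite[Theorem~B]{GH}, $L_{ij}$ is mapped onto $\tilde L_{ij}$. Now apply Theorem~B.
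\end{proof}

\section{The Lie algebra of an isoparametric submanifold}\label{algebra}

\subsection{Normalizations}
Choose affine functions $a_i$ on $\Sigma$ which vanish on $H_i$ and are positive on $C$. Let $h_i\in\nu$ be their gradients. We arrange that, for $i\sim j$, the ratio $\|h_i\|/\|h_j\|$ is the ratio of the lengths of the corresponding simple restricted roots of $\fs_{ij}$. This is possible because the graph is a tree or all these ratios are $1$. Since $C$ is a simplex,
\begin{equation}\label{simplex}
\sum_im_ih_i=0\quad\text{for suitable }m_i>0.
\end{equation}
After multiplying all $a_i$ by one positive constant, there is a point $d\in C$ with $a_i(d)=1$ for all $i$. We regard $\Sigma$ as the affine hyperplane $d+\nu$ in the vector space $\hat\Sigma=\R d\oplus\nu$, where $\R d$ is a formal summand. The $a_i$ then form a basis of $\hat\Sigma^*$. Rescaling the identification of $\fp^{ij}$ in (K3), we may assume that the simple restricted roots of $\fs_{ij}$ are $\langle h_i,\cdot\rangle$ and $\langle h_j,\cdot\rangle$.

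For $u\in E_i'$ let $X_u\in\fk_i$ be the field with $X_u(y)=-a_i(y)u$ for $y\in\Sigma$. In $\fs_{ij}$ the elements
\[ e(u)=\tfrac12(X_u+u),\qquad f(u)=\tfrac12(X_u-u) \]
fill out the root spaces of $\pm\langle h_i,\cdot\rangle$, and they are interchanged by the Cartan involution $\theta$. Let $\fm^{ij}$ be the centralizer of $\fa^{ij}$ in $\fk^{ij}$. For $u,v\in E'_i$ we have in $\fs_{ij}$
\begin{equation}\label{slicebracket}
[e(u),f(v)]=\tfrac12[X_u,X_v]_{\fm^{ij}}-\tfrac12\langle u,v\rangle h_i.
\end{equation}
In fact, the $\fm^{ij}$-component of $[X_u,X_v]$ is $(1+\theta)[e(u),f(v)]$. The $\fa^{ij}$-component of $[e(u),f(v)]$ is found by pairing with $\fa^{ij}$, using the invariant form of $\fs_{ij}$ that extends the inner product of $\fp^{ij}$.

\subsection{Gluing the slices}
The right hand side of~\eqref{slicebracket} has a meaning on all of $V$, and this is what allows us to glue. Let $u,v\in E_i'$. By (K3) there is a unique $Y\in\fk_i$ such that $[X_u,X_v]-Y$ vanishes on $\Sigma$. Denote by $\mu(u,v)$ the restriction of the linear part of this difference to
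\[ E'=E'_1\oplus\dots\oplus E'_{n+1}. \]
It preserves each summand. If $j\sim i$, it acts on $E_i'\oplus E_j'$ as $[X_u,X_v]_{\fm^{ij}}$. If $H_j\perp H_i$, it vanishes on $E'_j$ by (K2). Let $\fm\subset\mathfrak{so}(E')$ be the span of all $\mu(u,v)$, for all $i$. A Killing field $Z$ that is tangent to $M$ and vanishes on $\Sigma$ normalizes $\fk_i$, so $[Z,X_u]=X_{Z_*u}$. It follows that
\begin{equation}\label{equiv}
[Z,\mu(u,v)]=\mu(Zu,v)+\mu(u,Zv)\quad\text{for }Z\in\fm.
\end{equation}
In particular $\fm$ is a compact Lie algebra.

Let $\hat\fg_0=\fm\oplus\hat\Sigma$, with $\hat\Sigma$ central. Let $\fg_1=e(E')$ and $\fg_{-1}=f(E')$ be two copies of $E'$. For $Z\in\fm$, $y\in\hat\Sigma$, $u\in E_i'$ and $v\in E'_j$ define
\begin{align*}
[Z+y,e(u)]&=e(Zu+a_i(y)u),\\
[Z+y,f(u)]&=f(Zu-a_i(y)u),\\
[e(u),f(v)]&=\begin{cases}\frac12\mu(u,v)-\frac12\langle u,v\rangle h_i&\text{if }i=j,\\0&\text{if }i\neq j.\end{cases}
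\end{align*}
By~\eqref{equiv} the last bracket is $\hat\fg_0$-equivariant. Thus $\fg_{-1}\oplus\hat\fg_0\oplus\fg_1$ is a local Lie algebra. It has an involution $\theta$ which is $1$ on $\fm$, is $-1$ on $\hat\Sigma$, and interchanges $e(u)$ and $f(u)$.

By a construction of Kac~\cite[Prop.~4]{Ka1}, valid over $\R$ as well as over $\C$, every local Lie algebra is the part of degree $-1,0,1$ of a unique \emph{minimal} $\mathbb Z$-graded Lie algebra. Minimal means that it is generated by this part and that
\begin{equation}\label{min}
\text{no nonzero element of degree $\pm k$, $k\geq2$, commutes with $\fg_{\mp1}$.}
\end{equation}
Let $\hat\fg$ be the minimal algebra for our data. By uniqueness $\theta$ extends to $\hat\fg$, reversing degrees. The grading is the eigenspace decomposition of $\mathrm{ad}\,d$. The subalgebra generated by $\fg_{\pm1}$ is
\[ \fg=\bigoplus_{k\in\mathbb Z}\fg_k,\qquad\fg_0=[\fg_1,\fg_{-1}]=\fm\oplus\nu, \]
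and $\hat\fg=\R d\oplus\fg$. An element $Z+\xi$ of $\fg_0$ acts on $e(E'_i)$ as the sum of a skew map and the scalar $a_i(\xi)$. Hence \emph{$\fg_0$ acts faithfully on $\fg_1$}.

Let $\fg^i$ be the subalgebra generated by $e(E_i')$ and $f(E_i')$, and let $\fg^{ij}$ be generated by $\fg^i$ and $\fg^j$.

\begin{lem}\label{sub}
If $i\sim j$, there is an isomorphism $\fs_{ij}\to\fg^{ij}$ which takes $e(u)$ to $e(u)$ and $f(u)$ to $f(u)$ for all $u\in E'_i\oplus E'_j$. Each $\fg^i$ is simple. If $H_i\perp H_j$, then $\fg^i$ and $\fg^j$ commute.
\end{lem}

\begin{proof}
Let $i\sim j$, and grade $\fs_{ij}$ by the height of the restricted roots. It is generated by its parts of degree $\pm1$. Being simple, it is minimal, and its part of degree $0$ acts faithfully in degree $1$.

For $k\neq i,j$, the space $f(E'_k)$ commutes with $e(E_i'\oplus E_j')$, and likewise with $e$ and $f$ interchanged. So $\fg^{ij}$ inherits property~\eqref{min} from $\hat\fg$. Let $\mathfrak z$ be the set of elements of degree $0$ in $\fg^{ij}$ that commute with $e(E_i'\oplus E_j')$. They commute with $f(E_i'\oplus E_j')$ too, so $\mathfrak z$ is central. In both $\fg^{ij}$ and $\fs_{ij}$ the part of degree $0$ is spanned by the brackets $[e(u),f(v)]$. By~\eqref{slicebracket} these act in the same way on $E_i'\oplus E_j'$. Hence $\fg^{ij}/\mathfrak z$ and $\fs_{ij}$ are minimal with the same local part, and so they are isomorphic.

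The algebra $\fg^{ij}$ is perfect, as it contains $h_i$ and $h_j$. A finite dimensional perfect central extension of a simple Lie algebra is trivial by Levi's theorem. Thus $\mathfrak z=0$. It follows that $\fg^i$ is isomorphic to the subalgebra of real rank one of $\fs_{ij}$ generated by two opposite root spaces, which is simple (cf.~\cite[Ch.~IX, \S2]{He}).

Finally let $H_i\perp H_j$. Then $[e(E'_i),f(E'_i)]$ commutes with $e(E_j')$, and the same holds with $i$ and $j$ interchanged. So $[e(E_i'),e(E_j')]$ commutes with $\fg_{-1}$ and vanishes by~\eqref{min}. Applying $\theta$ gives $[f(E_i'),f(E_j')]=0$.
\end{proof}

\section{Realization as a loop algebra}\label{loop}

Extend $\theta$ complex linearly to $\hat\fg_\C$. Let $\kappa$ be the conjugation with respect to $\hat\fg$, and put $\omega=\kappa\theta=\theta\kappa$.

\subsection{The Cartan matrix}
For a set $I$ of one or two indices, let $\fg^I$ be $\fg^i$ or $\fg^{ij}$ accordingly, and put $\fl^I=\hat\fg_0+\fg^I$. By Lemma~\ref{sub}, $\fg^I$ is a semisimple ideal of $\fl^I$ on which $\theta$ is a Cartan involution. Its centralizer in $\fl^I$ lies in $\hat\fg_0$ and is isomorphic to a quotient of $\hat\fg_0$. So $\fl^I$ is finite dimensional and reductive, and on the derived algebra of $\fl^I_\C$ the map $\omega$ is the conjugation with respect to a compact form.

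Let $\mathfrak t$ be a maximal abelian subalgebra of $\fm$. Then $(\mathfrak t\oplus\hat\Sigma)_\C$ is an $\omega$-invariant Cartan subalgebra of every $\fl^I_\C$. Fix a set $\Pi_0$ of simple roots of $\fm_\C$. For $i=1,\dots,n+1$ let $\Pi_i$ be the set of lowest weights of the $\hat\fg_0$-module $e(E_i')_\C$. Call a root of $\fl^I_\C$ positive if it is a positive root of $\fm_\C$ or has positive degree. Roots of degree at least two are decomposable, and a root of degree one is indecomposable exactly when it is a lowest weight. So the simple roots of $\fl^I_\C$ form the set $\Pi_0\cup\bigcup_{i\in I}\Pi_i$.

Put $\Pi=\Pi_0\cup\Pi_1\cup\dots\cup\Pi_{n+1}$. For $\beta\in\Pi$ choose a root vector $e_\beta$ such that, with $f_\beta=-\omega e_\beta$ and $\beta^\vee=[e_\beta,f_\beta]$, we have $\beta(\beta^\vee)=2$. Any two elements of $\Pi$ are simple roots of a common $\fl^I_\C$. Therefore $(\gamma(\beta^\vee))_{\beta,\gamma\in\Pi}$ is a generalized Cartan matrix, and the $e_\beta$, $f_\beta$, $\beta^\vee$ satisfy the Chevalley--Serre relations. They lie in $\fg_\C$ and generate it, since the subalgebra they generate contains $[\fm,\fm]_\C$ and then $(\fg_{\pm1})_\C$.

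\begin{prop}\label{affine}
Each connected component of the Dynkin diagram of $\Pi$ is of affine type and is not contained in $\Pi_0$.
\end{prop}

\begin{proof}
A component contained in $\Pi_0$ would belong to a simple ideal of $\fm_\C$ on whose coroots all the lowest weights vanish. This ideal would act trivially on $E'_\C$, which is impossible.

The vector $h_i$ lies in the derived algebra of $\fl^{\{i\}}$. So it is a linear combination of the $\beta^\vee$ with $\beta\in\Pi_0\cup\Pi_i$. We have $\gamma(h_i)=0$ for $\gamma\in\Pi_0$ and $\gamma(h_i)=\|h_i\|^2$ for $\gamma\in\Pi_i$. The inverse of a Cartan matrix of finite type has nonnegative entries and positive diagonal. Hence the coefficients of $h_i$ are nonnegative, and positive on $\Pi_i$. Now~\eqref{simplex} gives
\[ \sum_{\beta\in\Pi}c_\beta\beta^\vee=0,\quad\text{with all }c_\beta\geq0\text{ and }c_\beta>0\text{ for }\beta\notin\Pi_0. \]
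Applying $\gamma\in\Pi$, we see that $c_\gamma=0$ forces $c_\beta=0$ for all neighbors $\beta$ of $\gamma$. Every component contains a vertex outside $\Pi_0$, so all $c_\beta$ are positive. Thus the Cartan matrix of each component has a positive null vector. This characterizes the affine type~\cite[Cor.~4.3]{Ka2}.
\end{proof}

\subsection{The involution}
Let $\fu$ be a compact semisimple Lie algebra and $\sigma$ an automorphism with $\sigma^N=1$. Let $\fu_k\subset\fu_\C$ be the eigenspace of $\sigma$ for the eigenvalue $e^{2\pi\ii k/N}$, and put
\[ L(\fu,\sigma)=\bigoplus_{k\in\mathbb Z}\fu_kt^k. \]
If $\fu$ is simple, this algebra has no graded ideals other than $0$ and itself. For if $\mathfrak j\neq0$ is one, then $[L(\fu,\sigma),\mathfrak j]$ is nonzero, graded and stable under $t^{\pm N}$, and so is the loop algebra of a nonzero ideal of $\fu_\C$.

We use two standard theorems on an indecomposable affine Cartan matrix. First, the Chevalley--Serre relations are defining relations for the derived Kac-Moody algebra~\cite[Thm.~9.11]{Ka2}. Second, grade this algebra by giving each $e_\beta$ degree $0$ or $1$, not all $0$. Then its center lies in degree $0$, and the quotient by the center is graded isomorphic to some $L(\fu,\sigma)$ with $\fu$ simple. The isomorphism can be chosen so that the antilinear involution $e_\beta\mapsto-f_\beta$ becomes $\xi t^k\mapsto\bar\xi t^{-k}$, where the bar is the conjugation with respect to $\fu$ \cite[Ch.~7, 8, in particular Thm.~8.5]{Ka2}.

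The normal form for $\theta$ in the next proposition is the familiar one for involutions of the second kind, cf.~\cite{HPTT,HG}.

\begin{prop}\label{real}
There are $\fu$ and $\sigma$ as above, an involution $\rho$ of $\fu$ with $\rho\sigma\rho=\sigma^{-1}$, and a graded isomorphism $\fg_\C\cong L(\fu,\sigma)$ under which
\[ \omega(\xi t^k)=\bar\xi t^{-k},\qquad\theta(\xi t^k)=\rho(\xi)t^{-k}. \]
Either $\fu$ is simple, or it is the sum of two copies of a simple algebra which are preserved by $\sigma$ and interchanged by $\rho$.
\end{prop}

\begin{proof}
By Proposition~\ref{affine} and the first theorem just quoted, the direct sum of the derived Kac-Moody algebras of the components of $\Pi$ maps onto $\fg_\C$. The map is graded if $e_\beta$ has degree $0$ for $\beta\in\Pi_0$ and degree $1$ otherwise. It kills the centers, because $\fg_0$ acts faithfully on $\fg_1$. So $\fg_\C$ is the quotient of a direct sum of loop algebras by a graded ideal. This ideal is a sum of some of the summands, and it contains no $e_\beta$. Hence it is zero. Thus $\fg_\C$ is a direct sum of loop algebras of simple algebras, one for each component, and $\omega$ has the required form on each of them.

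The summands are the minimal graded ideals. They are therefore permuted by $\kappa$, and in the same way by $\theta$. The sum over a $\kappa$-orbit is the complexification of an ideal $\mathfrak j$ of $\fg$. It contains some $e_\beta$ with $\beta\notin\Pi_0$, so $\mathfrak j$ meets some $\fg^i$ nontrivially. The $\fg^{ij}$ with $i\sim j$ are simple and the graph is connected, so $\mathfrak j=\fg$. Thus there is one summand, or there are two which are interchanged by $\theta$.

Suppose there are two, the first being $L(\fu',\sigma')$. Identify the second with $L(\fu',\sigma'^{-1})$ by $\theta(\xi t^k)\mapsto\xi t^{-k}$. Then the assertion holds with $\fu=\fu'\oplus\fu'$, $\sigma=\sigma'\oplus\sigma'^{-1}$ and $\rho$ the interchange of the summands.

Suppose there is one, and let $z$ be multiplication by $t^N$. The map $\theta z\theta z$ has degree zero and commutes with all inner derivations. It has an eigenvector in $(\fg_0)_\C$, and its eigenspaces are graded ideals. So $\theta z\theta=cz^{-1}$ for a scalar $c$. Conjugating with $\omega$ and using $\omega z\omega=z^{-1}$ gives $|c|=1$. We compose our isomorphism with an automorphism $\xi t^k\mapsto\zeta^k\xi t^k$, $|\zeta|=1$. This does not change the form of $\omega$, and for suitable $\zeta$ it makes $c=1$. Then $\theta$ preserves the image of $z-1$, which is the kernel of the evaluation at $t=1$. So it induces an involution $\rho$ of $\fu_\C$. Since $\theta$ reverses degrees, $\theta(\xi t^k)=\rho(\xi)t^{-k}$ and $\rho\sigma\rho=\sigma^{-1}$. Since $\theta$ commutes with $\omega$, $\rho$ preserves $\fu$.
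\end{proof}

\section{The classification}\label{class}

We now construct a path group orbit $\tilde M$ to which Theorem~B applies. Put $\rho_0=\rho$, $\rho_1=\sigma\rho$ and $\ell=\pi/N$. Both $\rho_0$ and $\rho_1$ are involutions of $\fu$, and both are $-1$ on $\nu\subset\fu_0$. Let $G$ be the simply connected group with Lie algebra $\fu$. Let $P=P(G,K_0\times K_1)$ act on $\tilde V=L^2([0,\ell],\fu)$.

\subsection{The Hilbert space}
Let $\fg=\fk\oplus\fp$ be the decomposition into the $\pm1$-eigenspaces of $\theta$, and put $t=e^{\ii\tau}$. The fixed algebra $\fk\oplus\ii\fp$ of $\omega$ consists of the trigonometric polynomials $w:\R\to\fu$ with $w(\tau+2\ell)=\sigma w(\tau)$, and $(\theta w)(\tau)=\rho w(-\tau)$. So $X\in\fk$ satisfies $\rho_0X(0)=X(0)$ and $\rho_1X(\ell)=X(\ell)$. Restriction to $[0,\ell]$ therefore embeds $\fk$ in the Lie algebra of $P$.

Likewise $\ii\fp$ consists of the trigonometric polynomials with
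\[ w(-\tau)=-\rho_0w(\tau),\qquad w(2\ell-\tau)=-\rho_1w(\tau). \]
Every element of $\tilde V$ has a unique extension to $\R$ with these symmetries, and the extension is $2\pi$-periodic. By Fourier expansion, the injective map
\[ d+\fp\to\tilde V,\qquad d+v\mapsto\ii v|_{[0,\ell]}, \]
has dense image. As $\mathrm{ad}\,d=-\ii\,\partial/\partial\tau$, we have $\ii[X,d+v]=[X,\ii v]-X'$ for $X\in\fk$. So this map carries the adjoint action of $\fk$ on $d+\fp$ to the infinitesimal action of $P$. We use it to regard $d+\fp$, and in particular $\Sigma=d+\nu$, as a subset of $\tilde V$.

Let $b(v,w)$ be the mean value over $[0,2\pi]$ of the Killing form of $v(\tau)$ and $w(\tau)$. This form on $\fg_\C$ is invariant under $\theta$ and $\mathrm{ad}\,\hat\fg$. On $\fp$ it is a positive multiple of the inner product induced from $\tilde V$. For $i\sim j$, its pull-back to $\fp^{ij}$ under Lemma~\ref{sub} is an invariant inner product. By irreducibility it is $c_{ij}$ times the one induced from $V$, where $c_{ij}=b(h_i,h_i)/\|h_i\|^2$. The graph being connected, all $c_{ij}$ are equal. If $H_i\perp H_j$, then $b(h_i,h_j)=0$, because $\fg^i$ is perfect and commutes with $\fg^j$. Hence we can scale the inner product of $\fu$ so that
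\begin{equation}\label{metric}
\text{$V$ and $\tilde V$ induce the same inner products on $\nu$ and on all $\fp^{ij}$, $i\sim j$.}
\end{equation}

\subsection{The orbit}
The weights of $\hat\Sigma$ on $\fg$ are $0$ and $\pm a$, where $a$ runs over a set $\Lambda$ of nonzero, nonnegative integral combinations of the $a_i$. For $a\in\Lambda$ let $\fp_a$ be the image of the weight space of $a$ under $1-\theta$. By the invariance of $b$, the decomposition $\fp=\nu\oplus\bigoplus_{a\in\Lambda}\fp_a$ is orthogonal. If $e$ has weight $a$, then
\begin{equation}\label{action}
[e+\theta e,y]=-a(y)(e-\theta e)\quad\text{for }y\in\hat\Sigma.
\end{equation}
Let $\tilde M$ be the $P$-orbit of $x\in\Sigma\subset\tilde V$.

\begin{lem}\label{model}
$\tilde M$ is a principal orbit. It is a connected, complete, full and irreducible isoparametric submanifold. Its affine normal space at $x$ is $\Sigma$, and its alcove containing $x$ is $C$. For a focal hyperplane $H$, the eigenspace $\tilde E_H$ is the sum of those $\fp_a$ for which $a$ vanishes on $H$.
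\end{lem}

\begin{proof}
All $a\in\Lambda$ are positive at $x$. By~\eqref{action} all $\fp_a$ are tangent to $\tilde M$, so the normal space at $x$ is contained in $\nu$. On the other hand, $\Sigma$ consists of constant paths whose values commute and are negated by $\rho_0$ and $\rho_1$. It is therefore contained in a section, and this section is normal to $\tilde M$ at $x$. So $\Sigma$ is both a section and the affine normal space. By~\S\ref{path}, $\tilde M$ is principal and isoparametric. It is connected, and it is complete since the action is proper.

The shape operator $A_\xi$, $\xi\in\nu$, maps $[X,x]$ to the tangential part of $-[X,\xi]$. By~\eqref{action} it acts on $\fp_a$ as the scalar $-a(\xi)/a(x)$. Thus the focal hyperplanes are the zero sets in $\Sigma$ of the nonconstant $a\in\Lambda$, and $\tilde E_H$ is as stated. All $a\in\Lambda$ are positive on $C$, and the $a_i$ belong to $\Lambda$. So $C$ is an alcove and the Weyl group is $W$. The curvature normals span $\nu$, so $\tilde M$ is full.

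Suppose that $\tilde M$ is an extrinsic product. As $W$ is irreducible, one factor has codimension zero. Its tangent space is then a nonzero subspace of $\tilde V$ orthogonal to $g_*\nu$ for all $g\in P$. By differentiation it is orthogonal to the $\fk$-submodule $\mathfrak q\subset\fp$ generated by $\nu$. Now $\mathfrak q$ contains $(1-\theta)\fg_0=\nu$, and it contains $(1-\theta)\fg_1$ by~\eqref{action}. For $e\in\fg_1$ and $e'\in\fg_k$ we have
\[ [e+\theta e,e'-\theta e']=(1-\theta)[e,e']+(1-\theta)[\theta e,e']. \]
Since $\fg_{k+1}=[\fg_1,\fg_k]$ for $k\geq1$, induction on $k$ gives $\mathfrak q=\fp$. But $\fp$ is dense in $\tilde V$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $i\sim j$. The weights that vanish on $F_{ij}$ are combinations of $a_i$ and $a_j$, and their weight spaces lie in $\fg^{ij}$. Lemma~\ref{model} therefore gives $\tilde V_{ij}=\nu+(\fg^{ij}\cap\fp)$. The isomorphism of Lemma~\ref{sub} commutes with $\theta$ and fixes $h_i$ and $h_j$. Together with the identity on $\nu$ it defines a linear map $\psi_{ij}:V_{ij}\to\tilde V_{ij}$, which is an isometry by~\eqref{metric}.

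The algebras $\fk^{ij}$ and $\fg^{ij}\cap\fk$ both act trivially on $F_{ij}$. So the map $x+v\mapsto x+\psi_{ij}v$ intertwines their actions. It takes $L_{ij}$ onto the orbit of $x$ under the connected subgroup of $P$ with Lie algebra $\fg^{ij}\cap\fk$. This orbit is a compact submanifold of $\tilde M$, and its tangent space at $x$ is $T_x\tilde L_{ij}$. As $P$ preserves each curvature distribution, the orbit is an integral manifold of the distribution defining $\tilde L_{ij}$. Hence it equals $\tilde L_{ij}$.

It remains to check compatibility. Two different spaces $V_{ij}$ meet in $\nu$ or in a space $\nu\oplus E_i$. For $u\in E_i'$, the map $\psi_{ij}$ sends $u$ to $e(u)-f(u)$ and intertwines $(X_u)_*$ with $\mathrm{ad}(e(u)+f(u))$. Neither expression depends on $j$. In $\fs_{ij}$ the root space of twice a simple root is spanned by brackets of vectors in the simple root space. So $\nu\oplus E_i$ is spanned by $\nu$, $E'_i$ and the vectors $(X_u)_*v$ with $u,v\in E_i'$. Thus the restriction of $\psi_{ij}$ to $\nu\oplus E_i$ is independent of $j$.

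By Theorem~B, $M$ is congruent to $\tilde M$. The statement about $G$ follows from Proposition~\ref{real}.
\end{proof}

As a consequence we obtain the infinite dimensional analogue of Dadok's theorem.

\begin{cor}
Let a connected Hilbert Lie group act on $V$ by an isometric, proper Fredholm, polar action of cohomogeneity at least two, and assume that its principal orbits are full and irreducible. Then the action is orbit equivalent to that of a group $P(G,K_0\times K_1)$ as in Theorem~A.
\end{cor}

\begin{proof}
The principal orbits are isoparametric, and all orbits are the parallel and focal manifolds of any principal one~\cite{Te1,PT}. The same is true for $P(G,K_0\times K_1)$. So the congruence of Theorem~A maps orbits onto orbits.
\end{proof}

\end{document}
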